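\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Definition}[subsection]{Definition}
\newtheorem{Fact}[subsection]{Fact}
\newtheorem{Remark}[subsection]{Remark}
\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}\noindent\thesubsection.\label{#1}\ }

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
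\DeclareMathOperator{\cl}{cl}
\renewcommand{\phi}{\varphi}

\title{A variety and its abstract Chow group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth projective complex variety $X$ gives rise to an abstract group $\CH_0(X)$ of zero-cycles modulo rational equivalence, and to the subset
\[
\tag{*}
S(X)=\{[x]: x\in X(\CC)\}\subset \CH_0(X).
\]
For varieties of dimension at least $2$ and positive geometric genus, we prove that every isomorphism of the data (*) is, modulo a countable stabilizer, an automorphism of $\CC$ followed by an algebraic correspondence. In particular, a variety with very ample canonical bundle is determined among such varieties, as a scheme, by (*), and also by its ordered Grothendieck group. For curves, the reconstruction from (*) is a theorem of Zilber.
\end{abstract}

\maketitle

\section{Introduction}

Answering a conjecture of Bogomolov, Korotiaev and Tschinkel \cite{BKT}, Zilber showed in \cite{Zil} that a smooth projective curve of genus at least $2$ over an algebraically closed field is determined, as a scheme, by its abstract group of divisor classes together with the set of classes of its points. The same data exist in every dimension. For a smooth connected projective complex variety $X$, let $\CH_0(X)$ be the group of zero-cycles modulo rational equivalence, and let $S(X)$ be the set of classes of points. The Torelli problem of \cite{BKT} then reads: does the pair $(\CH_0(X),S(X))$, with no topology and no ground field attached, remember $X$?

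Zilber's theorem has been extended to subvarieties of semiabelian varieties \cite{CH} and to generalized Jacobians of curves \cite{CDH}. For a variety of higher dimension these results concern its image in the Albanese variety, so they say nothing about a simply connected variety. The reconstruction theorems of \cite{KLOS} and \cite{CO} take the Zariski topology as given, and the motivic Torelli theorem of \cite{FV} starts from an isomorphism that is already algebraic. As far as we know, the problem for $\CH_0$ itself has not been solved in any case where this group is infinite dimensional. By Mumford \cite{Mum} and Roitman \cite{Ro1}, it is infinite dimensional whenever $\dim X\ge 2$ and the geometric genus $p_g(X)=h^0(K_X)$ is positive.

We solve the problem for all such varieties. For $\sigma\in\Aut(\CC)$, write $X^\sigma$ for the conjugate variety and $\sigma_*:\CH_0(X)\to\CH_0(X^\sigma)$ for the natural isomorphism. Put
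\[
\Stab(X)=\{c\in \CH_0(X): S(X)+c=S(X)\}.
\]

\begin{introtheorem}\label{T:main}
Let $X$, $X'$ be smooth connected projective complex varieties, each of dimension at least $2$ and of positive geometric genus. Let
\[
\phi:\CH_0(X)\to\CH_0(X')
\]
be an isomorphism of abstract groups with $\phi(S(X))=S(X')$. Then there are $\sigma\in\Aut(\CC)$, a smooth connected projective variety $Z$, and generically finite surjective morphisms $f:Z\to X^\sigma$, $f':Z\to X'$ with the following properties.
\begin{enumerate}
\item The group $\Stab(X')$ is countable, and for all $z\in Z(\CC)$,
\[
\phi\sigma_*^{-1}[f(z)]-[f'(z)]\in\Stab(X').
\]
\item For all $j\geq 1$ we have $f^*H^0(X^\sigma,\Omega^j)=f'^*H^0(X',\Omega^j)$.
\item If the canonical maps of $X$ and $X'$ are birational onto their images, then $\phi=\beta_*\sigma_*$ for a birational map $\beta:X^\sigma\dashrightarrow X'$. If moreover $K_X$ and $K_{X'}$ are ample, then $\beta$ is an isomorphism.
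\end{enumerate}
\end{introtheorem}

Part (3) applies, for instance, to smooth hypersurfaces of degree at least $n+3$ in $\PP^{n+1}$. Part (2) shows in general that the pair determines the transcendental Hodge structures of $X$, up to conjugation of $X$ (Corollary \ref{C:hodge}). Neither the correspondence nor the stabilizer can be removed from (1); see Remark \ref{R:abelian}. We do not treat varieties with $p_g=0$. Some hypothesis is needed, since $X$ and $X\times\PP^1$ have the same pair.

The proofs in \cite{Zil,CH,CDH} obtain a field from Zilber's restricted trichotomy (see \cite{CHY}), which is a theorem about constructible relations. Rational equivalence is given by a countable union of closed conditions, so that theorem is not available here. In Section \ref{S:model} we prove a substitute for its conclusion: the pair recognizes the subgroups of cycles defined over sufficiently large algebraically closed subfields of $\CC$. In Section \ref{S:proof} a theorem of Evans and Hrushovski turns this into the automorphism $\sigma$, and we construct $Z$. Section \ref{S:K0} contains an application to Grothendieck groups.

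\section{Model theory}\label{S:model}

The goal of this section is Theorem \ref{T:full}. It plays the part that \emph{fullness} plays in \cite{CH}. Our arguments are modelled on those used for reducts of algebraically closed fields, with orbits in place of definable sets and ``countable'' in place of ``finite''. No theorem of model theory is assumed.

\para{P:conventions}
Let $X$ be as in Theorem \ref{T:main}, and put $n=\dim X$, $M=\CH_0(X)$, $S=S(X)$. Fix a model of $X$ over an algebraically closed field $k_0\subset\CC$ of finite transcendence degree. From now on, a \emph{field} is a countable algebraically closed subfield of $\CC$ containing $k_0$. It is \emph{small} if its transcendence degree is finite, and \emph{large} otherwise. The group $\Gamma_F=\Aut(\CC/F)$ acts on $X(\CC)$ and on $M$.

For a tuple $a$ of numbers or points, $F\gen a$ is the smallest field containing $F$ over which $a$ is defined, and $\td(a/F)$ is its transcendence degree over $F$. We call $a$ \emph{independent from} $F'\supset F$ \emph{over} $F$ if $\td(a/F')=\td(a/F)$.

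We use the following freely. Isomorphisms between fields extend to $\CC$. If $F_1,F_2$ are algebraically independent over $F$, then two $F$-embeddings of $F_1$ and $F_2$ into $\CC$ with algebraically independent images have a common extension in $\Gamma_F$. In particular, two $\Gamma_F$-conjugate tuples that are both independent from $F'$ over $F$ are $\Gamma_{F'}$-conjugate.

Our geometric input is the following; see \cite{Mum}, \cite{Ro1} and \cite[Chapter 10]{Voi}.

\begin{Fact}[Mumford, Roitman]\label{F:MR}
Let $z\in M$, let $n_1,\dots,n_m\in\ZZ$, and put
\[
R=\Big\{x\in X^m(\CC):\sum n_i[x_i]=z\Big\}.
\]
\begin{enumerate}
\item $R$ is a countable union of Zariski closed sets.
\item If $\eta$ is a holomorphic form of positive degree on $X$, then $\sum n_i\mathrm{pr}_i^*\eta$ vanishes on the smooth locus of every subvariety contained in $R$.
\end{enumerate}
\end{Fact}

An irreducible complex variety is not a countable union of proper closed subsets. So if it is defined over $F$, then a $\Gamma_F$-stable countable union of closed subsets that contains an $F$-generic point is the whole variety. We refer to this, combined with Fact \ref{F:MR}(1) and the properness of $X$, as \emph{specialization}.

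\begin{Lemma}\label{L:definition}
For each $z\in M$ there is a small field $k_0\gen z$ such that the orbit $\Gamma_Fz$ is a single point if $F\supset k_0\gen z$, and is uncountable otherwise. If $z=\sum n_i[x_i]$, then the $x_i$ may be chosen in $X(k_0\gen z)$.
\end{Lemma}

\begin{proof}
The set $R$ of Fact \ref{F:MR} has countably many maximal irreducible closed subsets. Let $W$ be one of them, and let $k_0\gen z$ be the smallest field over which $W$ is defined. Then $W$ has a point over $k_0\gen z$, so $\Gamma_F$ fixes $z$ when $F\supset k_0\gen z$. Conversely, if $\Gamma_Fz$ is countable, then $W$ has countably many conjugates over $F$, and is therefore defined over $F$.
\end{proof}

\para{P:dimension}
The notation and facts of \ref{P:conventions} now apply to tuples from $M$. Let $M_F$ be the subgroup fixed by $\Gamma_F$. It is generated by $X(F)$, hence countable, and $M_F\cap M_{F'}=M_{F\cap F'}$. Since each $X^m$ has countably many subvarieties defined over $F$, the group $\Gamma_F$ has countably many orbits on $M$.

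For a non-empty $\Gamma_F$-stable set $D\subset M^m$, put
\[
\dim D=\sup_{a\in D}\td(a/F).
\]
This does not change when $F$ is enlarged, because every tuple has a conjugate independent from the larger field. The dimension is $0$ exactly when $D$ is countable. If a $\Gamma_F$-stable set projects onto $D$ with all fibres of dimension $e$, then its dimension is $\dim D+e$.

\begin{Lemma}\label{L:moving}
Let $Y$ be a smooth connected projective variety over a field $E$, and let $F$ have infinite transcendence degree over $E$. Then every $x\in Y(F)$ is rationally equivalent to an integer combination of points of $Y(F)$ that are generic over $E$.
\end{Lemma}

\begin{proof}
Choose $y\in Y(F)$ generic over $E\gen x$, and an irreducible curve through $x$ and $y$ defined over $E'=E\gen{x,y}$. Any point of this curve that is generic over $E'$ is generic in $Y$ over $E$. Let $C$ be the normalization, $d$ its genus, and $\tilde x$ a lift of $x$. Take independent generic points $y_0,\dots,y_d\in C(F)$ over $E'$. The class of $\tilde x-y_0+y_1+\dots+y_d$ is generic in $\Pic^d(C)$ over $E'$, so it is the class of a sum of $d$ points of $C(F)$ that are generic over $E'$.
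\end{proof}

\para{P:delta}
Let $\eta$ be a holomorphic $j$-form on $X$ defined over $F$, with $j\geq1$. By specialization and Fact \ref{F:MR}(2), the rule $[x]\mapsto x^*\eta$ defines a homomorphism
\[
\delta_\eta:M\to\Omega^j_{\CC/F},
\]
and this homomorphism vanishes on $M_F$.

Fix a non-zero holomorphic $n$-form $\omega$ over $k_0$. Put $V=\Omega^1_{\CC/k_0}$ and $\delta=\delta_\omega:M\to\bigwedge^nV$. Let $V_F\subset V$ be the $\CC$-span of $dF$, so that $\delta(M_F)\subset\bigwedge^nV_F$. If $x$ is not generic over $k_0$, then $\delta[x]=0$. If $x$ is generic over $k_0$, then $\delta[x]$ spans the line $\bigwedge^nV_{k_0\gen x}$, and consequently $k_0\gen{[x]}=k_0\gen x$.

The next lemma is a relative form of the infinite dimensionality theorem of Mumford and Roitman.

\begin{Lemma}\label{L:growth}
Let $H\subset M$ be a $\Gamma_F$-stable subgroup of finite dimension. If $x$ is generic over $k_0$ and $[x]\in H$, then $\td(x/F)\le1$.
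\end{Lemma}

\begin{proof}
Suppose $r=\td(x/F)\ge2$, and let $x_1,\dots,x_N$ be independent conjugates of $x$ over $F$. We may write
\[
\delta[x_i]=\xi_i\wedge v_{i1}\wedge\dots\wedge v_{ir},
\]
where $\xi_i\in\bigwedge^{n-r}V_F$ is non-zero and decomposable, and the $v_{ij}$ are linearly independent modulo $V_F$. Let $z=\sum[x_i]\in H$. Contract $\delta(z)$ with a linear form that is $1$ on $v_{i1}$ and vanishes on $V_F$ and on all the other $v$'s. The result, $\pm\xi_i\wedge v_{i2}\wedge\dots\wedge v_{ir}$, lies in $\bigwedge^{n-1}V_{F\gen z}$. Hence $v_{i2}\in V_{F\gen z}$ for every $i$, and $\td(z/F)\ge N$. This is impossible for $N>\dim H$.
\end{proof}

We now introduce the notions that depend only on the abstract pair.

\begin{Definition}\label{D:closure}
Let $G$ be the group of automorphisms of the group $M$ that map $S$ onto itself. For a finite set $A\subset M$, let $G_A$ be its pointwise stabilizer. A set is \emph{$A$-invariant} if it is stable under $G_A$. For $B\subset M$, the \emph{closure} $\cl(B)$ consists of those $z\in M$ for which $G_Az$ is countable for some finite $A\subset B$.\footnote{This replaces the model-theoretic algebraic closure of $B$.}
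\end{Definition}

Clearly $\cl(B)$ is a subgroup containing $B$, and $\cl(\cl(B))=\cl(B)$. If $A\subset M_F$, then $\Gamma_F$ acts through $G_A$. So $M_F$ is closed, by Lemma \ref{L:definition}. The main result of this section is a converse.

\begin{Theorem}\label{T:full}
Let $k$ be a large field. Then $\cl(M_k\cup b)=M_{k\gen b}$ for every finite tuple $b$ from $M$. Consequently, the countable closed subsets of $M$ containing $M_k$ are exactly the groups $M_F$ with $F\supset k$.
\end{Theorem}

\para{P:regular}
For a finite tuple $a$ and a finite set $A$, put $\dim(a/A)=\dim G_Aa$. This is finite, since $G$ preserves the number of points needed to write a class, and it is at least $\td(a/F)$ whenever $A\subset M_F$. We write $Ab$ for the union of $A$ and the entries of $b$.

The first difficulty is that elements of $G$ are not known to preserve dimension. Say that $a$ is \emph{regular over} $A$ if
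\[
\dim(ga/gB)=\dim(a/B)\qquad\text{for all $g\in G_A$ and all finite $B\supset A$.}
\]
This property persists when $A$ is enlarged. If it holds, then all fibres of $G_B(a,b)\to G_Bb$ have the same dimension, so for every tuple $b$ and every finite $B\supset A$,
\[
\tag{$+$}
\dim(ab/B)=\dim(a/Bb)+\dim(b/B).
\]
There are three easy sources of regular tuples.
\begin{enumerate}
\item A concatenation of tuples regular over $A$ is regular over $A$, by $(+)$.
\item If $\dim(a/A)\le1$, then $a$ is regular over $A$. Indeed, $\dim(ga/gB)$ is $0$ or $1$ according as $G_Ba$ is countable or not.
\item If $b$ is regular over $A$ and $a\subset\cl(Ab)$, then $a$ is regular over $A$. Indeed, $(+)$ gives $\dim(a/B)=\dim(b/B)-\dim(b/Ba)$.
\end{enumerate}

We will show that every tuple is regular over suitable parameters. We start with points on a curve, which we place inside an invariant group of finite dimension. The finite intersection in the next proof is in the style of the Baldwin--Saxl chain condition (see \cite{Poi}).

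\begin{Lemma}\label{L:hull}
Let $C\to X$ be a morphism from a smooth connected projective curve, defined over a large field $F$. There are a finite set $A\subset M_F$ and an $A$-invariant subgroup $H$ of finite dimension that contains the classes of all points of $C$.
\end{Lemma}

\begin{proof}
Let $d$ be the genus of $C$. Choose a small field $E\subset F$ over which the morphism and a point $c_0\in C$ are defined. Let $T\subset M$ be the set of differences of two sums of $d$ elements of $S$. It is $G$-stable and has finite dimension. The image $J$ of the Jacobian of $C$ in $M$ is contained in $T$, and it is the image of
\[
\pi:C^d\to M,\qquad (c_1,\dots,c_d)\mapsto \sum[c_i]-d[c_0].
\]
Take $N>\dim T$ and independent generic points $b_1,\dots,b_N\in C^d(F)$ over $E$. Put
\[
O=\{z\in T: z+\pi(b_i)\in T\text{ for }i=1,\dots,N\}.
\]
Let $z\in O$. As $\td(z/E)<N$, the number $\td(z/E\gen{b_1,\dots,b_i})$ cannot drop at every step, so some $b_i$ is generic over $E\gen z$. By specialization, $z+J\subset T$. Thus $O=\{z\in M:z+J\subset T\}$.

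It follows that $0\in O$ and $O+J=O$. Hence the group $H_0=\{z:O+z=O\}$ satisfies $J\subset H_0\subset T$. Take $H=H_0+\ZZ[c_0]$ and $A=\{[c_0],\pi(b_1),\dots,\pi(b_N)\}$.
\end{proof}

\begin{Lemma}\label{L:cosets}
Let $L\subset M$ be a $\Gamma_F$-stable subgroup of finite dimension, and let $D$ be a non-empty $\Gamma_F$-stable union of cosets of $L$. Then $\dim D\ge\dim L$, with equality if and only if $D/L$ is countable.
\end{Lemma}

\begin{proof}
A countable union of cosets has dimension $\dim L$, as one sees by adjoining representatives to $F$. It remains to show that $\dim D=\dim L$ implies that $D/L$ is countable.

Given $z\in D$, choose $w\in z+L$ with $\td(w/F\gen z)=\dim L$. Then $w$ is independent from $F\gen z$ over $F$. So $z+L$ contains every $\Gamma_F$-conjugate of $w$ that is independent from $F\gen z$. For $\gamma\in\Gamma_F$, a conjugate of $w$ independent from $F\gen{z,\gamma z}$ therefore lies in both $z+L$ and $\gamma z+L$. Thus each coset in $D$ is $\Gamma_F$-stable, and $\Gamma_F$ has only countably many orbits on $M$.
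\end{proof}

The following argument adapts the analysis of a group of finite Morley rank by subgroups generated by minimal sets (see \cite[Chapter 2]{Poi}).

\begin{Lemma}\label{L:groups}
Let $F$ be a large field, $A\subset M_F$ a finite set, and $H$ an $A$-invariant subgroup of finite dimension. After enlarging $A$ to another finite subset of $M_F$, every element of $H$ is regular over $A$.
\end{Lemma}

\begin{proof}
It is enough to find the enlargement inside $M$. An element of $\Gamma_{k_0\gen A}$ then moves it into $M_F$, preserving $H$ and all dimensions.

Call an $A$-invariant subgroup $L\subset H$ \emph{good} if, for all $z\in H$ and all finite $B\supset A$, the number
\[
\dim(G_Bz+L)-\dim G_Bz
\]
is unchanged when $(z,B)$ is replaced by $(gz,gB)$ with $g\in G_A$. The zero subgroup is good, and goodness persists when $A$ is enlarged. Enlarge $A$ and choose a good $L$ so that $\dim L$ is as large as possible. If $\dim L=\dim H$, then $\dim(G_Bz+L)$ is always $\dim H$, and we are done. Suppose that $\dim L<\dim H$.

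Consider the subsets of $H$ that are unions of cosets of $L$, are invariant over some finite set, and have dimension greater than $\dim L$. Let $Q$ be one of least dimension, say $e$. We may assume that $Q=-Q$ and, enlarging $A$, that $Q$ is $A$-invariant. The group $L'$ generated by $Q$ contains $L$ and has larger dimension. We get a contradiction by showing that $L'$ is good.

Fix $B\supset A$, and write $O_z=G_Bz+L$. For $z,z'\in H$ with $z'-z\in Q$, consider
\[
R=G_B(z,z')+(L\times L),
\]
which projects onto $O_z$ and onto $O_{z'}$. The fibre over $w\in O_z$ is a $Bw$-invariant union of cosets of $L$ contained in $w+Q$. By the minimality of $e$ and Lemma \ref{L:cosets}, its dimension is $\dim L$ if it consists of countably many cosets, and $e$ otherwise. The group $L^2\rtimes G_B$ is transitive on $R$, so the number of cosets is the same for all $w$. It is also the same for $gR$ when $g\in G_A$. The same statements hold for the second projection.

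Computing $\dim R$ from both projections, we find that $\dim O_{z'}-\dim O_z$ is unchanged when $g\in G_A$ is applied to $(z,z',B)$. Adding up such differences, we get the same conclusion whenever $z'-z\in L'$. Finally,
\[
\dim(G_Bz+L')-\dim(G_Bz+L)=\max_{z'\in z+L'}\big(\dim O_{z'}-\dim O_z\big).
\]
As $L$ is good, so is $L'$.
\end{proof}

We can now show that the pair sees those curves that pass through a generic point. Tuples whose transcendence degree equals their dimension, as used in the proof, are analogues of the \emph{coherent} tuples of \cite{Cas}.

\begin{Proposition}\label{P:curves}
Let $F$ be a large field, and let $x$ be generic over $k_0$ with $\td(x/F)=1$. Then $\dim([x]/A)=1$ for some finite $A\subset M_F$.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{L:hull} to the normalization of the locus of $x$ over $F$, and then apply Lemma \ref{L:groups}. We obtain $A\subset M_F$ and an $A$-invariant group $H\ni[x]$ of finite dimension, all tuples from which are regular over $A$. Put $E=k_0\gen A$ and $D=G_A[x]\subset H\cap S$. Certainly $\dim D\ge1$. Suppose that $\dim D\ge2$.

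Let $H_1$ be the group generated by $D$. Choose $u_0\in H_1$ with $\td(u_0/E\gen x)=\dim H_1$. Both $u_0$ and $u_0+[x]$ have transcendence degree $\dim H_1$ over $E$. Since $\delta[x]\ne0$, one of them, call it $u$, satisfies $\delta(u)\ne0$. Note that $\td(u/E)=\dim(u/A)$.

Write $u=\sum\pm y_i$ with $y_i\in D$, and let $y=(y_i)$. After moving $y$ by an element of $G_{Au}$, we may assume that $\td(y/E\gen u)=\dim(y/Au)$. Then $(+)$ gives $\td(y/E)=\dim(y/A)$. For each $i$ we have
\[
\td(y/E)=\td(y_i/E)+\td(y/E\gen{y_i})\le\dim(y_i/A)+\dim(y/Ay_i)=\dim(y/A),
\]
so equality holds term by term, and $\td(y_i/E)=\dim D\ge2$. By Lemma \ref{L:growth}, no $y_i$ is the class of a point generic over $k_0$. Hence $\delta(y_i)=0$ for all $i$, contradicting $\delta(u)\ne0$.
\end{proof}

\begin{Lemma}\label{L:internal}
Let $k$ be a large field, and let $P$ be the set of $p\in M$ such that $\dim(p/A)\le1$ for some finite $A\subset M_k$. Then $M=\cl(P)$.\footnote{In model-theoretic language, $M$ is almost internal to orbits of dimension one.}
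\end{Lemma}

\begin{proof}
We show that $M_F\subset\cl(P)$ when $F$ has finite transcendence degree $r$ over $k$, by induction on $r$. By Lemma \ref{L:moving} it suffices to treat $y=[x]$ with $x\in X(F)$ generic over $k_0$, and we may assume $F=k\gen x$. If $r=0$ then $y\in P$ trivially, and if $r=1$ then $y\in P$ by Proposition \ref{P:curves}.

Let $r\ge2$. Choose intermediate fields $F_1,F_2$ of transcendence degree $r-1$ over $k$ such that $F_0=F_1\cap F_2$ has transcendence degree $r-2$ over $k$. Proposition \ref{P:curves} gives finite sets $A_i\subset M_{F_i}$ such that $D_i=G_{A_i}y$ has dimension $1$, for $i=1,2$. Put
\[
E_i=k_0\gen{A_i},\qquad E=E_1\cap E_2\subset F_0,\qquad E_{12}=k_0\gen{A_1,A_2}.
\]
Choose $\gamma\in\Gamma_E$ with $\gamma E_1\subset F_0$. The set $\gamma D_1$ is $\gamma A_1$-invariant of dimension $1$. It does not contain $y$, because $\td(y/F_0)=2$.

We claim that $(D_1\cap D_2)\setminus\gamma D_1$ lies in the countable set $M_{E_{12}}\cup M_{\gamma E_1}$. Let $z\in D_1\cap D_2$ lie outside this countable set, and let $\zeta$ be a finite tuple of numbers with $k_0\gen\zeta=k_0\gen z$. The loci of $\zeta$ over $E_1$, $E_2$ and $E_{12}$ are irreducible curves, so they coincide. This curve is then defined over $E$, and $\td(z/E)=1$. Thus $z$ and $\gamma^{-1}z$ are both independent from $E_1$ over $E$, and so they are $\Gamma_{E_1}$-conjugate. Hence $\gamma^{-1}z\in D_1$, which proves the claim.

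It follows that $y\in\cl(A_1\cup A_2\cup\gamma A_1)\subset\cl(M_{F_1}\cup M_{F_2})$, and the induction hypothesis applies.
\end{proof}

\para{P:rank}
Let $k$ be a large field. By Lemma \ref{L:internal} and \ref{P:regular}(1)--(3), every tuple is regular over some finite subset of $M_k$. Define
\[
\rk_k(a/b)=\min\{\dim(a/Ab): A\subset M_k\text{ finite}\},
\]
and write $\rk_k(a)$ when $b$ is empty. Taking $A$ sufficiently large in $(+)$, we get
\[
\tag{$++$}
\rk_k(ab/c)=\rk_k(a/bc)+\rk_k(b/c).
\]
Moreover $\rk_k(a)\ge\td(a/k)$, and $\rk_k(a/b)=0$ exactly when $a\subset\cl(M_k\cup b)$.

It remains to show that the rank never exceeds the transcendence degree. We first produce a system of coordinates on $X$ that the pair can see.

\begin{Lemma}\label{L:coordinates}
Let $k$ be a large field. There are a finite set $B\subset M_k$, an element $y\in S$, and $p_1,\dots,p_n\in\cl(By)$ such that, with $E=k_0\gen B$,
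\[
\td(p_i/E)=1\ \text{ for all } i,\qquad \td(p_1,\dots,p_n/E)=\td(y/E)=n.
\]
\end{Lemma}

\begin{proof}
Let $y$ be the class of a point generic over $k$. Since $\dim S=n$, we have $\rk_k(y)=n$. By Lemma \ref{L:internal} there is a tuple $p=(p_1,\dots,p_m)$ from $P$ with $y\in\cl(M_k\cup p)$. Take $m$ minimal. Then $(++)$ gives $\rk_k(p)=m$ and $\rk_k(p/y)=m-n$.

Adjoin the $p_i$ to $y$ one at a time. Exactly $m-n$ of them raise the rank. Collect these in a tuple $q$, and renumber the others as $p_1,\dots,p_n$. For a suitable finite $A\subset M_k$ we then have
\[
\dim(p_i/A)\le1\ \ (i\le m),\qquad \dim(p/A)=m,\qquad p_1,\dots,p_n\in\cl(Aqy).
\]
These conditions are preserved when an element of $G_A$ is applied to $(y,p)$. So we may assume in addition that $\td(p/k_0\gen A)=m$.

Put $B=Aq$. Then $\td(p_i/E)=1$ for $i\le n$, and $\td(p_1,\dots,p_n/E)=n$. These elements lie in the closed group $M_{E\gen y}$, so $\td(y/E)=n$. Finally, an element of $\Gamma_{k_0}$ moves $B$ into $M_k$.
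\end{proof}

\begin{Lemma}\label{L:rankone}
Let $k$ be a large field, and let $F$ have transcendence degree $1$ over $k$. Then $M_F=\cl(M_k\cup\{u\})$ for some $u$ with $\rk_k(u)=1$.
\end{Lemma}

\begin{proof}
Take $B,E,y,p_1,\dots,p_n$ as in Lemma \ref{L:coordinates}. Write $z\approx z'$ if $z$ and $z'$ have the same closure over $M_k$. Let $U$ be the set of $\Gamma_E$-conjugates of $y$ in $M_F\setminus M_k$, and let $P_i$ be the set of $\Gamma_E$-conjugates of $p_i$ in $M_F\setminus M_k$. Thus $U$ consists of the classes of the points of $X(F)\setminus X(k)$ that are generic over $E$. By Lemma \ref{L:moving}, $U\cup M_k$ generates $M_F$. By Proposition \ref{P:curves}, $\rk_k(u)=1$ for $u\in U$. So it suffices to show that all elements of $U$ are equivalent. By $(++)$,
\[
\tag{*}
u\in U,\quad e\in\cl(M_k\cup\{u\})\setminus M_k\quad\Longrightarrow\quad e\approx u.
\]

Let $u=\gamma y\in U$, with $\gamma\in\Gamma_E$. The elements $\gamma p_i$ lie in $\cl(Bu)$, and $E\gen{\gamma p_1,\dots,\gamma p_n}=E\gen u$. So one of them lies outside $M_k$. By (*), every element of $U$ is therefore equivalent to an element of some $P_i$.

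Next let $e\in P_i$ and $e'\in P_j$, where $i\ne j$ and $E\gen e\ne E\gen{e'}$. These two fields are algebraically independent over $E$, as are $E\gen{p_i}$ and $E\gen{p_j}$. Since $F$ is large, there is $\gamma\in\Gamma_E$ with
\[
\gamma p_i=e,\qquad\gamma p_j=e',\qquad\gamma(E\gen y)\subset F.
\]
Then $\gamma y\in U$, and (*) gives $e\approx\gamma y\approx e'$.

As $e'$ runs over $P_j$, the field $E\gen{e'}$ runs over the infinitely many fields $E\gen t$ with $t\in F\setminus k$. Since $n\ge2$, any two elements of $P_i$ are thus equivalent to a common element of $P_j$, for each $j\ne i$. Hence $\bigcup_iP_i$ lies in a single equivalence class, and so does $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:full}]
Let $r=\td(b/k)$, and choose fields $k=F_0\subset\dots\subset F_r=k\gen b$, each of transcendence degree $1$ over the previous one. Lemma \ref{L:rankone} gives elements $u_i$ with $M_{F_i}=\cl(M_k\cup\{u_1,\dots,u_i\})$, and finite sets $A_i\subset M_{F_{i-1}}$ with $\dim(u_i/A_i)=1$. Since $\rk_k(A_i/u_1\dots u_{i-1})=0$, formula $(++)$ gives $\rk_k(u_i/u_1\dots u_{i-1})\le1$. Hence every tuple from $M_{F_r}$ has rank at most $r$. For $z\in M_{F_r}$ we conclude that
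\[
\rk_k(z/b)=\rk_k(zb)-\rk_k(b)\le r-\td(b/k)=0.
\]
So $M_{k\gen b}\subset\cl(M_k\cup b)$, and the reverse inclusion holds because $M_{k\gen b}$ is closed. If $N\supset M_k$ is countable and closed, applying this to all tuples from $N$ gives $N=M_{k\gen N}$.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

\subsection*{Summary}
Let $X$, $X'$ and $\phi$ be as in Theorem \ref{T:main}. We choose $k_0$ so that both varieties are defined over it, and mark the objects attached to $X'$ with a prime. The proof has three steps.
\begin{enumerate}
\item By Theorem \ref{T:full}, $\phi$ permutes the fields containing a suitable large field $k$. This permutation comes from an automorphism $\sigma$ of $\CC$. After removing $\sigma$, the map $\phi$ preserves fields of definition.
\item A homomorphism that preserves fields of definition commutes with field automorphisms, up to an error in a fixed countable group.
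\item The locus of a generic point and its image is the required correspondence.
\end{enumerate}

The first step uses the following result of Evans and Hrushovski \cite{EH}; see also \cite{Gis}.

\begin{Fact}\label{F:EH}
Let $k\subset L$ be an extension of algebraically closed fields, of any cardinality, with transcendence degree at least $5$. Consider the algebraically closed intermediate fields of transcendence degree $1$ over $k$. Every permutation of this set that preserves algebraic dependence over $k$ in both directions is induced by an automorphism of $L$ mapping $k$ onto itself.
\end{Fact}

We also need two lemmas.

\begin{Lemma}\label{L:stab}
We have $\Stab(X)\subset M_{k_0}$. If the canonical map of $X$ is birational onto its image, then $\Stab(X)=0$.
\end{Lemma}

\begin{proof}
Let $c\in\Stab(X)$, let $x$ be generic over $k_0\gen c$, and choose a point $y$ with $[y]=[x]+c$. Contract $\delta[y]=\delta[x]+\delta(c)$ with linear forms vanishing on $V_{k_0\gen c}$. Their restrictions to $V_{k_0\gen x}$ are arbitrary, so $V_{k_0\gen y}$ contains every hyperplane of $V_{k_0\gen x}$. As $n\ge2$, it follows that $k_0\gen y=k_0\gen x$. Hence $c=[y]-[x]$ is defined over $k_0\gen x\cap k_0\gen c=k_0$.

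Consequently $x^*\eta=y^*\eta$ for every holomorphic $n$-form $\eta$ over $k_0$. So the canonical map takes the same value at $x$ and $y$, both of which are generic over $k_0$. If it is birational onto its image, then $x=y$ and $c=0$.
\end{proof}

Part (1) of the next lemma is proved by translating by a generic point of a Jacobian. Generic translates are used in a similar way in \cite[Lemma 4.3]{Zil} and \cite[\S2]{CDH}; compare also \cite{Zie}.

\begin{Lemma}\label{L:local}
Let $k$ be a field, and let $\theta:M\to M'$ be a homomorphism with $\theta(M_F)\subset M'_F$ for all fields $F\supset k$.
\begin{enumerate}
\item If $F\supset k$, $\td(z/F)\le1$ and $\rho\in\Gamma_F$, then $\theta(\rho z)-\rho\theta(z)\in M'_F$.
\item If $\theta$ vanishes on $M_K$, where $K$ has infinite transcendence degree over $k$, then $\theta(M)\subset M'_K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Put $c_\rho(z)=\theta(\rho z)-\rho\theta(z)$. This element is additive in $z$, lies in $M'_{F\gen{\rho z}}$, and depends on $\rho$ only through its restriction to $F\gen z$. The class $z$ is a combination of points of $X(F\gen z)$, each of which lies on a curve defined over $F$. So we may assume that $z=j(a)$, where $a$ is a point of the Jacobian $J$ of a curve over $F$ mapping to $X$, and $j:J(\CC)\to M$ is the natural homomorphism.

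Let $b\in J$ be generic over $F\gen{a,\rho a}$. There is $\rho'\in\Gamma_{F\gen b}$ agreeing with $\rho$ on $F\gen a$. Then $c_{\rho'}(j(b))=0$, and therefore
\[
c_\rho(j(a))=c_{\rho'}(j(a+b))\in M'_{F\gen{\rho a}}\cap M'_{F\gen{\rho a+b}}.
\]
Since $\rho a+b$ is generic over $F\gen{\rho a}$, this intersection is $M'_F$.

(2) We show that $\theta(z)\in M'_K$ by induction on $r=\td(z/K)$, the case $r=0$ being given. Let $r\ge1$, and let $s=(s_1,\dots,s_{r-1})$ be any tuple from $K\gen z$ that is algebraically independent over $K$. The intersection of all the fields $K\gen s$ is $K$, so it suffices to show that $\theta(z)\in M'_{K\gen s}$. Choose $K_0\subset K$ of finite transcendence degree over $k$ such that $\td(z/F)=1$, where $F=K_0\gen s$.

We claim that $\theta(M_{F\gen t})\subset M'_F$ for some $t\notin F$. If $r=1$, any $t\in K\setminus K_0$ will do. If $r\ge2$, take $t_1,t_2\in K$ algebraically independent over $K_0$, and put $t=t_1s_1+t_2$. Choose $\gamma\in\Gamma_K$ with $\gamma s$ independent from $K\gen s$ over $K$. The tuple $(s,t,\gamma s,\gamma t)$ generates the same field over $K_0$ as $(s,\gamma s,t_1,t_2)$, so it is algebraically independent over $K_0$. Hence
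\[
F\gen t\cap K\subset F\gen t\cap\gamma(F\gen t)=K_0.
\]
Since $F\gen t\subset K\gen s$, the induction hypothesis gives $\theta(M_{F\gen t})\subset M'_{F\gen t}\cap M'_K=M'_{K_0}$. This proves the claim.

Now choose $\rho\in\Gamma_F$ with $\rho z\in M_{F\gen t}$. By the claim and (1), $\rho\theta(z)\in M'_F$. Hence $\theta(z)\in M'_F$, as required.
\end{proof}

We prove Theorem \ref{T:main} in paragraphs \ref{P:sigma}--\ref{P:birational}.

\para{P:sigma}
The groups $M_F$ and $M'_F$ are countable. Taking the union of a suitable increasing sequence of fields, we find a large field $k$ with $\phi(M_k)=M'_k$. A large field $F$ is generated by the fields $k_0\gen{[x]}$ with $x\in X(F)$ generic over $k_0$. So for large fields, $M_F\subset M_{F'}$ if and only if $F\subset F'$, and likewise for $X'$.

The map $\phi$ preserves closures. By Theorem \ref{T:full}, applied to both varieties, there is an automorphism $\alpha$ of the ordered set of fields containing $k$ such that
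\[
\phi(M_F)=M'_{\alpha(F)}.
\]
The atoms of this ordered set are the fields of transcendence degree $1$ over $k$, and algebraic dependence among them is expressed by joins. By Fact \ref{F:EH} there is $\sigma\in\Aut(\CC)$, with $\sigma(k)=k$, that agrees with $\alpha$ on atoms. Every field containing $k$ is the join of its atoms, so $\sigma(F)=\alpha(F)$ for all $F\supset k$.

We replace $X$ by $X^\sigma$ and $\phi$ by $\phi\sigma_*^{-1}$, enlarging $k_0$ inside $k$ so that $X^\sigma$ is defined over it. We then have
\[
\phi(M_F)=M'_F\qquad\text{for all }F\supset k.
\]
In other words, $k\gen{\phi(z)}=k\gen z$ for all $z\in M$. In particular $\dim X'=\dim S'=\dim S=n$.

\para{P:equivariance}
Fix a field $K$ of infinite transcendence degree over $k$. For $\tau\in\Gamma_K$, the homomorphism $\theta=\tau^{-1}\phi\tau-\phi$ maps $M_F$ into $M'_F$ for all $F\supset k$, and it vanishes on $M_K$. Lemma \ref{L:local}(2) gives
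\[
\tag{**}
\phi(\tau z)-\tau\phi(z)\in M'_K\qquad\text{for all }\tau\in\Gamma_K,\ z\in M.
\]

\para{P:correspondence}
Let $x\in X$ be generic over $K$, and choose $x'\in X'$ with $[x']=\phi[x]$. Then $x'$ is generic over $K$, and $K\gen{x'}=K\gen x$. Let $Z$ be a projective desingularization, over $K$, of the locus of $(x,x')$ over $K$. Its projections $f:Z\to X$ and $f':Z\to X'$ are generically finite and surjective.

Let $z\in Z$ be generic over $K$. Then $(f(z),f'(z))=(\tau x,\tau x')$ for some $\tau\in\Gamma_K$. By (**), the class
\[
c=\phi[f(z)]-[f'(z)]
\]
lies in $M'_K$. Adding $c$ to the class of the $K$-generic point $f'(z)$ gives an element of $S'$, so $S'+c\subset S'$ by specialization. As $\phi[f(z)]$ is also the class of a $K$-generic point, the same argument gives $S'-c\subset S'$. Thus $c\in\Stab(X')$.

By Lemma \ref{L:moving}, the $K$-generic points generate $\CH_0(Z)$. So the homomorphism $\phi f_*-f'_*$ takes all its values in $\Stab(X')$, which is countable by Lemma \ref{L:stab}. This proves (1).

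\para{P:forms}
Let $\eta'$ be a holomorphic $j$-form on $X'$ defined over $K$. If $\tau\in\Gamma_K$ fixes the point $x$, then (**) gives $[\tau x']-[x']\in M'_K$. By \ref{P:delta}, the element
\[
x'^*\eta'\in\Omega^j_{K(x,x')/K}=K(x,x')\otimes_{K(x)}\Omega^j_{K(x)/K}
\]
is therefore fixed by all such $\tau$, and so it lies in $\Omega^j_{K(x)/K}$. That is, $f'^*\eta'=f^*\eta$ for a rational form $\eta$ on $X$. This form is holomorphic, since $(\deg f)\eta$ is the trace of the holomorphic form $f'^*\eta'$.

If instead $\tau$ fixes $x'$, then (**) gives $[\tau x]-[x]\in\phi^{-1}(M'_K)=M_K$. So the same argument applies with $X$ and $X'$ exchanged. This proves (2).

\para{P:birational}
Suppose that both canonical maps are birational onto their images. Then the function fields of $X$ and $X'$ are generated by ratios of holomorphic $n$-forms. By (2), they have the same image in the function field of $Z$. Together they generate that field, so $f$ and $f'$ are birational. Put $\beta=f'f^{-1}$. By Lemma \ref{L:stab} we have $\Stab(X')=0$, so $\phi f_*=f'_*$, that is, $\phi=\beta_*$. If the canonical bundles are ample, then each variety is the $\operatorname{Proj}$ of its canonical ring, and $\beta$ is an isomorphism. This proves (3), and with it Theorem \ref{T:main}. \qed

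\medskip
Let $T^j(X)$ be the smallest rational sub-Hodge structure of $H^j(X,\QQ)$ whose complexification contains $H^{j,0}(X)$. For a K3 surface, $T^2(X)$ is the rational transcendental lattice.

\begin{Corollary}\label{C:hodge}
In the situation of Theorem \ref{T:main}, the varieties $X$ and $X'$ have the same dimension $n$, and there are isomorphisms of Hodge structures $T^j(X^\sigma)\simeq T^j(X')$ for all $j\ge1$. For $j=n$, the isomorphism multiplies the intersection form by a positive rational number.
\end{Corollary}

\begin{proof}
The maps $f^*$ and $f'^*$ are injective morphisms of Hodge structures. By Theorem \ref{T:main}(2), they map $T^j(X^\sigma)$ and $T^j(X')$ onto the same subspace of $H^j(Z,\QQ)$. In degree $n$ they multiply the intersection forms by $\deg f$ and $\deg f'$.
\end{proof}

\begin{Remark}\label{R:abelian}
Isogenous abelian varieties $A$, $A'$ have isomorphic pairs. Indeed, isogenies induce isomorphisms on $\CH_0\otimes\QQ$ \cite{Bea}, so $[t]-[0]$ is torsion for every torsion point $t$. By Roitman's theorem \cite{Ro2}, the Albanese map is injective on torsion classes. Hence these are all the torsion classes, and $[x+t]=[x]+[t]-[0]$. So $S(A)$ is the full preimage of its image modulo torsion. An isogeny identifies the two pairs modulo torsion. This identification lifts, because both torsion subgroups are divisible and isomorphic to $(\QQ/\ZZ)^{2n}$.

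Now take $A$ and $A'$ to be the squares of elliptic curves with endomorphism rings $\ZZ[i]$ and $\ZZ[2i]$. No conjugate of $A$ is birational to $A'$, so the conclusion of Theorem \ref{T:main}(3) fails. Nor can the difference in Theorem \ref{T:main}(1) vanish identically. Distinct points of an abelian variety have distinct classes, so the image of $Z$ in $A^\sigma\times A'$ would be the graph of a bijection, hence of a birational map.
\end{Remark}

\section{Recovering varieties from Grothendieck groups}\label{S:K0}

Gabriel \cite{Gab} proved that a Noetherian scheme is determined by its category of coherent sheaves. We show that, when the canonical bundle is very ample, the Grothendieck group of this category and its positive cone already suffice.

\para{P:K0}
For a smooth connected projective complex variety $X$, let $K_0(X)$ be the Grothendieck group of coherent sheaves, and let $K_0^+(X)$ be the set of classes of coherent sheaves. We do not use the ring structure.

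\begin{Corollary}\label{C:K0}
Let $X$, $X'$ be smooth connected projective complex varieties of dimension at least $2$ with very ample canonical bundles. If some isomorphism of abstract groups $K_0(X)\to K_0(X')$ maps $K_0^+(X)$ onto $K_0^+(X')$, then $X$ and $X'$ are isomorphic as schemes.
\end{Corollary}

The proof uses the following known consequence of Roitman's theorem.

\begin{Lemma}\label{L:injective}
The homomorphism $\CH_0(X)\to K_0(X)$, $[x]\mapsto[\mathcal O_x]$, is injective.
\end{Lemma}

\begin{proof}
Applying the Chern character shows that a class $z$ in the kernel is torsion. Let $\mathcal P$ be a Poincar\'e bundle on $X\times\Pic^0(X)$. The homomorphism
\[
K_0(X)\to\Pic(\Pic^0(X)),\qquad a\mapsto\det R\,\mathrm{pr}_{2*}(\mathrm{pr}_1^*a\otimes\mathcal P),
\]
sends $[\mathcal O_x]$ to the restriction of $\mathcal P$ to $\{x\}\times\Pic^0(X)$. On zero-cycles of degree $0$ this is the Albanese map. So $z$ is a torsion class with trivial Albanese image, and $z=0$ by \cite{Ro2}.
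\end{proof}

\begin{proof}[Proof of Corollary \ref{C:K0}]
Call a non-zero element of $K_0^+(X)$ \emph{minimal} if it is not a sum of two non-zero elements of $K_0^+(X)$. A non-zero coherent sheaf has an eventually positive Hilbert polynomial. Hence its class is non-zero, and each $[\mathcal O_x]$ is minimal. Every non-zero coherent sheaf surjects onto some $\mathcal O_x$, so there are no other minimal elements.

By Lemma \ref{L:injective}, the minimal elements and the subgroup they generate form a copy of $S(X)\subset\CH_0(X)$. The given isomorphism therefore restricts to an isomorphism of pairs, and Theorem \ref{T:main}(3) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bea} A. Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. 273 (1986), 647--651.

\bibitem{BKT} F. Bogomolov, M. Korotiaev and Yu. Tschinkel, \emph{A Torelli theorem for curves over finite fields}, Pure Appl. Math. Q. 6 (2010), 245--294.

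\bibitem{Cas} B. Castle, \emph{Zilber's restricted trichotomy in characteristic zero}, J. Amer. Math. Soc. 37 (2024).

\bibitem{CDH} B. Castle, I. Dan-Cohen and A. Hasson, \emph{A curve and its abstract generalized Jacobian}, arXiv:2605.09155.

\bibitem{CH} B. Castle and A. Hasson, \emph{Reconstructing abelian varieties via model theory}, arXiv:2504.04307.

\bibitem{CHY} B. Castle, A. Hasson and J. Ye, \emph{Zilber's trichotomy in Hausdorff geometric structures}, arXiv:2405.02209.

\bibitem{CO} B. Castle and R. O'Gorman, \emph{Topological reconstruction theorems over uncountable algebraically closed fields}, arXiv:2607.14472.

\bibitem{EH} D. M. Evans and E. Hrushovski, \emph{The automorphism group of the combinatorial geometry of an algebraically closed field}, J. London Math. Soc. (2) 52 (1995), 209--225.

\bibitem{FV} L. Fu and C. Vial, \emph{A motivic global Torelli theorem for isogenous K3 surfaces}, arXiv:1907.10868.

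\bibitem{Gab} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France 90 (1962), 323--448.

\bibitem{Gis} J. Gismatullin, \emph{Combinatorial geometries of field extensions}, arXiv:0903.1338.

\bibitem{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson and W. Sawin, \emph{What determines an algebraic variety?}, Ann. of Math. Studies 216, Princeton University Press, 2023.

\bibitem{Mum} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969), 195--204.

\bibitem{Poi} B. Poizat, \emph{Stable groups}, Math. Surveys and Monographs 87, Amer. Math. Soc., 2001.

\bibitem{Ro1} A. A. Roitman, \emph{Rational equivalence of zero-cycles}, Math. USSR-Sb. 18 (1972), 571--588.

\bibitem{Ro2} A. A. Roitman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. (2) 111 (1980), 553--569.

\bibitem{Voi} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

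\bibitem{Zie} M. Ziegler, \emph{A note on generic types}, preprint, 2006.

\bibitem{Zil} B. Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. IMRN (2014), no. 5, 1425--1439.

\end{thebibliography}

\end{document}
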